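# Arithmetic level raising and the congruence subgroup property for Shimura curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Tian proved that the Abel–Jacobi map from the supersingular locus of an odd-dimensional Hilbert modular variety is surjective modulo a maximal ideal of the Hecke algebra, under large image and multiplicity hypotheses. We work integrally and assume only that the ideal is non-Eisenstein and that its cohomology lies in the middle degree. We give a necessary and sufficient condition for surjectivity and determine the kernel. The main new input is a proof of Serre's congruence subgroup conjecture for quaternion algebras over totally real fields that split at exactly one real place. It implies Ihara's lemma for Shimura curves at every non-Eisenstein ideal.

## 1. Introduction

### 1.1. The level raising map

Let $F$ be a totally real field of odd degree $g=2r+1$. Let $B\neq M_2(\mathbb Q)$ be a totally indefinite quaternion algebra over $F$, and let $\mathrm{Sh}_K$ be its Shimura variety of neat level $K$. Let $p$ be an odd prime, inert in $F$, such that $B$ is split and $K$ is maximal at $\mathfrak p=pO_F$. Put $q=p^g$, and let $\bar X$ be the geometric special fibre of $\mathrm{Sh}_K$ at $p$.

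Liu and Tian [LT] showed that the irreducible components of the supersingular locus of $\bar X$ have codimension $r+1$ and are indexed by a set $\mathfrak B\times\Sigma$. Here $|\mathfrak B|=\binom gr$, and $\Sigma$ is the set of superspecial points, which is the Shimura set of a definite quaternion algebra ramified at $\mathfrak p$.

The $q^2$-Frobenius acts on $\Sigma$ as translation by a central idèle supported at $\mathfrak p$. We twist the $\mathbb F_{q^2}$-structure of $\bar X$ by the inverse of this translation, so that all the components become rational. Under the hypotheses of [LT], the translation acts trivially on the localized groups below, and the twist changes nothing.

Let $\ell\ne p$ be a prime. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$, with residue field $k$. Let $\mathbb T=\mathcal O[T_v,S_v^{\pm1}]$ be the Hecke algebra away from a finite set containing the bad primes and those above $p\ell$. A maximal ideal $\mathfrak m$ with residue field $k$ is *non-Eisenstein* if there is an absolutely irreducible $\bar\rho_{\mathfrak m}:G_F\to GL_2(k)$ whose Frobenius polynomials are $t^2-T_vt+N(v)S_v$.

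To define the Abel–Jacobi map as in [LT], one needs
$$H^i(\mathrm{Sh}_K(\mathbb C),k)_{\mathfrak m}=0\quad\text{for } i\neq g.\tag{V}$$
Assume (V), and put
$$M=\mathcal O[\mathfrak B\times\Sigma]_{\mathfrak m},\qquad H=H^g(\bar X,\mathcal O(r+1))_{\mathfrak m},\qquad I=\operatorname{Ann}_{\mathbb T}H .$$
The generic and special fibres have the same cohomology ([LT, Lemma 4.4], after Lan–Stroh). So $H$ is $\mathcal O$-free and the other localized cohomology groups vanish. The cycle class map and the Hochschild–Serre spectral sequence then give
$$\mathrm{AJ}:M\longrightarrow H^1(\mathbb F_{q^2},H)=H/(\sigma-1)H,$$
where $\sigma$ is the arithmetic Frobenius of $\mathbb F_{q^2}$.

### 1.2. Previous results

**Level raising.** Suppose that $\mathfrak m$ comes from a cuspidal representation $\Pi$ of parallel weight 2, and that $\bar\rho_{\mathfrak m}(\mathrm{Frob}_{\mathfrak p})$ has eigenvalues $\pm(1,q)$. Liu and Tian [LT, Theorem 1.3] proved that $\mathrm{AJ}$ is surjective modulo $\mathfrak m$ under the following assumptions:

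- $\ell\ge g+2$, and $\ell$ is prime to the level, the discriminant and a class number;
- $\bar\rho_{\mathfrak m}$ and its conjugates satisfy Dimitrov's large image condition, from which they deduce (V);
- $\dim_k H/\mathfrak mH=2^g\dim(\Pi_B^\infty)^K$;
- $\ell\nmid\prod_{j=1}^g(q^{2j}-1)$.

They prove injectivity only for $g=3$, under further multiplicity and ramification hypotheses [LT, Proposition 5.13]. They ask for the optimal conditions in [LT, Remark 5.3]. Caraiani and Tamiozzo [CT] have since proved (V) whenever $\ell>2$ and $\bar\rho_{\mathfrak m}$ has non-solvable image.

**Ihara's lemma.** The proof in [LT] depends on Ihara's lemma for Shimura curves. Diamond and Taylor [DT] proved it over $\mathbb Q$, with restrictions at $\ell$. Over totally real fields the best result is due to Manning and Shotton [MS]. It requires that $\ell>2$ and that the image of $\bar\rho_{\mathfrak m}$ contain a conjugate of $SL_2(\mathbb F_\ell)$, with a further condition when $\ell=5$.

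**The congruence subgroup problem.** As noted in [MS], Ihara's original argument would need Serre's congruence subgroup conjecture [Se1] for quaternion division algebras. Rapinchuk [Ra] described that case in March 2026 as completely open. It is known when a suitable infinite set of primes is inverted: a Chebotarev set (Prasad–Rapinchuk [PR]), or any set of positive density [Ra].

### 1.3. New results

**Theorem A.** *Let $\mathfrak m$ be non-Eisenstein and satisfy (V), with $H\ne0$. Suppose that $\bar\rho_{\mathfrak m}(\mathrm{Frob}_{\mathfrak p})$ has eigenvalues $\epsilon,\epsilon q$ with $\epsilon=\pm1$. Consider the condition*
$$\ell\nmid\prod_{j=1}^{(g+1)/2}(q^{2j}-1).\tag{$*$}$$

1. *If $(*)$ holds, then $\mathrm{AJ}$ induces an isomorphism*
$$M/IM\xrightarrow{\ \sim\ }H^1(\mathbb F_{q^2},H).$$
*Hence $M/JM\cong H^1(\mathbb F_{q^2},H/JH)$ for every ideal $J\supset I$, and in particular for $J=\mathfrak m$.*
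2. *If $g\geq3$ and $(*)$ fails, then $\mathrm{AJ}$ is not surjective, even modulo $\mathfrak m$.*
3. *If $g=1$, then $\mathrm{AJ}$ is surjective whether or not $(*)$ holds.*

So for $g\ge3$ the Liu–Tian map is injective whenever it is surjective, and no multiplicity hypothesis is needed.

In §7 we deduce from [CT] that (V) is automatic in part (1) unless $\bar\rho_{\mathfrak m}$ is dihedral. We also show that (V) holds for every non-Eisenstein $\mathfrak m$ if $\ell>5g+1$ and $\ell$ is unramified in $F$. The theorem therefore covers CM forms and base change forms, which [LT] excludes. We do not prove (V) in the remaining cases.

In the next two theorems, $F$ is any totally real field, and $D$ is a quaternion division algebra over $F$ that is split at exactly one real place. Write $C_K$ for its Shimura curve of level $K$.

**Theorem B (Ihara's lemma).** *Let $K$ be neat, and let $\mathfrak p$ be a prime at which $D$ is split and $K$ is maximal. For every prime $\ell$, every non-Eisenstein $\mathfrak m$ and every torsion $\mathcal O$-module $A$, the map*
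$$\pi_1^*+\pi_2^*:H^1(C_K(\mathbb C),A)_{\mathfrak m}^{\oplus2}\to H^1(C_{K_0(\mathfrak p)}(\mathbb C),A)_{\mathfrak m}$$
*is injective. The cases $\ell=2$ and $\mathfrak p\mid\ell$ are allowed.*

**Theorem C (congruence subgroup property).** *Let $R\subset D$ be a maximal order, and let $S$ be a non-empty finite set of primes at which $D$ splits. Every finite-index subgroup of the norm one group $R[1/S]^1$ contains a principal congruence subgroup.*

### 1.4. Method

A finite quotient of $R[1/\mathfrak p]^1$ gives a covering of a Shimura curve that is compatible with the Hecke correspondence at $\mathfrak p$. We reduce it modulo a prime $v$ whose Frobenius, in a large number field, is complex conjugation. A CM point shows that one supersingular point splits in the covering. The supersingular $\mathfrak p$-isogeny graph is connected, so they all split.

By a theorem of Ihara [Ih], the covering then also comes from the group in which $v$ is inverted. We combine these extensions over a Chebotarev set of primes $v$, and apply [PR].

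The use of a definite algebra at an auxiliary prime goes back to Ribet [Ri] and also appears in [MS]. The kernel in Theorem A is found by a version of Mazur's principle [Ri]. The passage from curves to $\bar X$ follows [LT] and uses a determinant computed by Tian and Xiao [TX].

## 2. Shimura curves

In §§2–5, $F$, $D$ and $R$ are as in Theorem C. We embed $F$ in $\mathbb R$ by the place at which $D$ splits. Write $\nu$ for the reduced norm, $G=SL_1(D)$, and $\mathbb A_f$ for the finite adèles of $F$. Levels $K$ are open subgroups of $\hat R^\times$, and $K(N)$ is the principal level. Then
$$C_K(\mathbb C)=D_+^\times\backslash\mathcal H\times\hat D^\times/K,$$
and $\nu$ identifies the set of components with $F_+^\times\backslash\mathbb A_f^\times/\nu(K)$. We call $K$ *neat* if every group $D^\times\cap hKh^{-1}$ is torsion-free modulo its centre. The components then have genus at least 2.

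A prime $v$ is *good* if $R_v\cong M_2(O_v)$ and $K\supset R_v^\times$. For good $v$, put $w_v=\mathrm{diag}(\varpi_v,1)$ and $K_0(v)=K\cap w_vKw_v^{-1}$. The degeneracy maps $C_{K_0(v)}\to C_K$ are
$$\pi_1[z,h]=[z,h],\qquad \pi_2[z,h]=[z,hw_v].$$
Both are bijective on components.

Put $U=K\cap G(\mathbb A_f)$ and $\Gamma=G(F)\cap U$. For a set $P$ of good primes, let $U_P\subset G(\mathbb A_f)$ be generated by $U$ and the groups $G(F_v)$ for $v\in P$. Put $\Gamma_P=G(F)\cap U_P$. When $P=\{v\}$ we write $\Gamma_v$.

By strong approximation, $\Gamma_v$ is dense in $SL_2(F_v)$. Its action on the tree gives [Se2, II.1.4]
$$\Gamma_v=\Gamma*_{\Gamma\cap\Gamma'}\Gamma',\qquad \Gamma'=G(F)\cap w_vKw_v^{-1}.\tag{2.1}$$

The following standard lemma lets us uniformize the components by norm one groups.

**Lemma 2.1.** *Let $S$ be a finite set of primes, and let $N\ge3$ be an integer prime to $S$. There is an open normal subgroup $K\subset\hat R^\times$, contained in $K(N)$ and containing $R_v^\times$ for $v\in S$, with the following property. If $K^*=K$, or $K^*=K_0(v)$ with $v$ good, then for all $h$*
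$$D^\times\cap hK^*h^{-1}=(F^\times\cap K)\cdot(G(F)\cap hK^*h^{-1}),$$
*and the second factor is torsion-free.*

*Proof.* Put $\mathcal U=F^\times\cap K(N)$. By Chevalley's theorem [Ch], there is a multiple $N'$ of $N$, prime to $S$, such that every unit congruent to 1 modulo $N'$ lies in $\mathcal U^2$. Take $K=\mathcal U\cdot K(N')$.

If $\gamma\in D^\times\cap hK^*h^{-1}$, then $\nu(\gamma)=u^2$ with $u\in\mathcal U$, and $\gamma/u$ has norm one. The last assertion holds because a root of unity congruent to 1 modulo $N\geq 3$ is trivial. ∎

Let $v$ be a good odd prime for a neat level $K$, and put $q_v=N(v)$. Write $\langle v\rangle$ for translation by the central idèle $\varpi_v$. A bar over a curve denotes its geometric special fibre. We use the following facts, due mainly to Carayol [Ca1]. See also [Ja], [CV, §3] and [MS, §2], and [Bu] for $F=\mathbb Q$.

**(F1)** Over $O_v$, the curve $C_K$ has a smooth projective model $\mathcal C_K$, and $C_{K_0(v)}$ has a regular semistable projective model. The maps $\pi_1,\pi_2$ and the prime-to-$v$ Hecke correspondences extend to these models.

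**(F2)** The curve $\bar C_{K_0(v)}$ is the union of two copies $i_1,i_2$ of $\bar C_K$, with $\pi_1i_1=\pi_2i_2=\mathrm{id}$. Each of the maps $a=\pi_2i_1$ and $b=\pi_1i_2$ is the $q_v$-Frobenius composed with a power of $\langle v\rangle$ independent of the level. The two copies cross at the points $i_1(s)=i_2(as)$, where $s$ runs over the supersingular set $\Sigma_K$.

**(F3)** Let $D'$ be the totally definite algebra ramified at $v$ and at the finite primes where $D$ ramifies. Then
$$\Sigma_K\cong D'^\times\backslash\hat D'^\times/K^vO_{D'_v}^\times,$$
compatibly with prime-to-$v$ translations and changes of level. Two supersingular points lie on the same component exactly when their reduced norms agree in $F_+^\times\backslash\mathbb A_f^\times/\nu(K)$.

**(F4)** A point with complex multiplication by $E$ has supersingular reduction if $v$ is inert in $E$.

Some references take $K^v$ sufficiently small. The facts descend to every neat level, because a finite group acting freely on the generic fibre of a smooth proper family of curves of genus at least 2 also acts freely on the special fibre. To see this, intersect the graph of an element with the diagonal.

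Put $\varphi=ba$. By (F2), *$\varphi$ is the $q_v^2$-Frobenius composed with a power of $\langle v\rangle$, and it fixes every supersingular point.*

The next lemma is Ihara's [Ih], and we include the proof. Let $W$ be the completion of the maximal unramified extension of $O_v$.

**Lemma 2.2.** *Let $Q$ be a finite group and $Y$ a $Q$-torsor on $\mathcal C_{K,W}$. Suppose that $\varphi$ lifts to a $Q$-equivariant endomorphism of $\bar Y$ that fixes every point above $\Sigma_K$. Then there is a $Q$-torsor $Y^\dagger$ on $\mathcal C_{K,W}$ with $\pi_1^*Y\cong\pi_2^*Y^\dagger$.*

*Proof.* Put $\bar Y^\dagger=b^*\bar Y$. On the copy $i_2$, both $\pi_1^*\bar Y$ and $\pi_2^*\bar Y^\dagger$ equal $b^*\bar Y$, and we use the identity. On the copy $i_1$ they are $\bar Y$ and $\varphi^*\bar Y$, and the lift of $\varphi$ identifies them.

At the node $i_1(s)$, both identifications are the identity of the fibre $\bar Y_s$. So they glue. Finally, finite étale covers of a proper $W$-scheme are equivalent to those of its special fibre. Hence $\bar Y^\dagger$ and the isomorphism lift to $W$. ∎

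## 3. The congruence subgroup property

### 3.1. Extending to one more prime

**Proposition 3.1.** *Let $K$ be as in Lemma 2.1, let $\mathfrak p$ be good, and let $f:\Gamma_{\mathfrak p}\to Q$ be a homomorphism to a finite group. There is a finite Galois extension $L/F$ inside $\mathbb C$ with the following property. For all but finitely many primes $v$ whose Frobenius class in $\mathrm{Gal}(L/F)$ contains complex conjugation, $f|_\Gamma$ extends to a homomorphism $\Gamma_v\to Q$.*

*Proof.* **Step 1: the field $L$.** Let $X$ and $X_0$ be the components of $C_K$ and $C_{K_0(\mathfrak p)}$ containing the image of $\mathcal H\times\{1\}$. Write $\pi_1^{\mathfrak p},\pi_2^{\mathfrak p}$ for the degeneracy maps at $\mathfrak p$, and put $X'=\pi_2^{\mathfrak p}(X_0)$.

By Lemma 2.1, the fundamental groups of $X$, $X'$ and $X_0$ are the three groups in the amalgam (2.1) for $\mathfrak p$. So $f$ gives $Q$-torsors $Y\to X$ and $Y'\to X'$, and an isomorphism
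$$(\pi_1^{\mathfrak p})^*Y\cong(\pi_2^{\mathfrak p})^*Y'\quad\text{on }X_0.\tag{3.1}$$
All of this descends to $\bar{\mathbb Q}$.

Choose a CM quadratic extension $E$ of $F$ that embeds in $D$. Choose a point $x\in X(\bar{\mathbb Q})$ with CM by $E$, and a point $y\in Y(\bar{\mathbb Q})$ above $x$. Take $L/F$ finite Galois such that:

- the curves, the torsors with their $Q$-actions, the isomorphism (3.1) and the point $y$ are defined over $L$;
- $L$ contains $E$;
- $L$ contains the class field $F_K$ of $F$ with Galois group $\mathbb A_f^\times/F^\times(K\cap\mathbb A_f^\times)$.

The field $F_K$ is totally real. Spread the curves, maps, torsors and (3.1) out over $O_L[1/N_0]$, with the curves smooth and proper. We take $N_0$ divisible by 2, by $\mathfrak p$, and by all primes that are not good or that ramify in $L$.

Let $v\nmid N_0$ lie below a prime $\tilde v$ of $L$ whose Frobenius is complex conjugation. Smooth proper models of curves of genus at least 2 are unique. So at $\tilde v$ our models of $X,X',X_0$ agree with those in (F1).

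The residue field of $\tilde v$ is $\kappa=\mathbb F_{q_v^2}$. The prime $v$ is inert in $E$ and splits completely in $F_K$. The latter implies that $\langle v\rangle$ acts trivially on $C_K$ and on $C_{K_0(\mathfrak p)}$. At both levels, therefore, $\varphi$ is the Frobenius over $\kappa$, and all supersingular points are $\kappa$-rational.

**Step 2: all supersingular points split.** Say that a $\kappa$-point *splits* in a torsor if its fibre has a $\kappa$-point. Every point of that fibre is then $\kappa$-rational.

By (F4), the reduction of $x$ is supersingular. It splits in $Y$, since the reduction of $y$ lies above it. Write it as $[h]$ with $h\in\hat D'^\times$, using (F3).

Every supersingular point $[h']$ of $X_\kappa$ has the form $[hu]$ with $u\in SL_2(F_{\mathfrak p})$. Indeed, $\nu(D'^\times)=F_+^\times$, so by (F3) we may arrange that $\nu(h')=\nu(h)$. Now apply strong approximation for $SL_1(D')$, which is split at $\mathfrak p$, to $h'h^{-1}$.

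For $u\in SL_2(F_{\mathfrak p})$, let $e(u)$ be the supersingular point $[hu]$ at level $K_0(\mathfrak p)$. It lies in $X_0(\kappa)$. Let $\Omega$ be the set of $u$ such that $e(u)$ splits in the torsor (3.1). We have shown that $1\in\Omega$.

By the left side of (3.1), whether $u\in\Omega$ depends only on $\pi_1^{\mathfrak p}e(u)$. So $\Omega$ is stable under right multiplication by $SL_2(O_{\mathfrak p})$. By the right side, it depends only on $\pi_2^{\mathfrak p}e(u)$. So $\Omega$ is also stable under right multiplication by $w_{\mathfrak p}SL_2(O_{\mathfrak p})w_{\mathfrak p}^{-1}$.

These two groups generate $SL_2(F_{\mathfrak p})$. Hence $\Omega$ is the whole group, and every supersingular point of $X_\kappa$ splits in $Y$.

**Step 3: the extension.** Extend $Y$ by the trivial torsor on the other components of $\mathcal C_{K,W}$. By Step 2, the Frobenius of $Y$ over $\kappa$ satisfies the hypothesis of Lemma 2.2. We obtain a torsor $Y^\dagger$ and an isomorphism $\pi_1^*Y\cong\pi_2^*Y^\dagger$ at level $K_0(v)$.

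Base change along an embedding $W\to\mathbb C$ that extends the inclusion $O_L\subset\mathbb C$. In the notation of (2.1) for $v$, the monodromy of $Y^\dagger$ gives a homomorphism $f^\dagger:\Gamma'\to Q$. Its restriction to $\Gamma\cap\Gamma'$ is conjugate to that of $f$. After conjugating $f^\dagger$, the two restrictions agree, and (2.1) gives the extension. ∎

### 3.2. Extending to many primes at once

The next argument is similar in spirit to those of [PR, §2].

**Lemma 3.2.** *Let $P$ be any set of good primes and $Q$ a finite group. Suppose that $f:\Gamma\to Q$ extends to $f_v:\Gamma_v\to Q$ for each $v\in P$. Then there is a homomorphism $f_P:\Gamma_P\to Q$ extending all the $f_v$.*

*Proof.* Let $\hat G$ be the arithmetic completion of $G(F)$, that is, its completion for the topology defined by the finite-index subgroups of $\Gamma$. The profinite completion $\hat\Gamma$ is open in $\hat G$. By strong approximation there is a surjection $\mathrm{pr}:\hat G\to G(\mathbb A_f)$ with $\mathrm{pr}^{-1}(U)=\hat\Gamma$; see [PR, §1].

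Put $\mathcal G_v=\mathrm{pr}^{-1}(U\cdot G(F_v))$ and $\mathcal G=\mathrm{pr}^{-1}(U_P)$. The groups $\mathcal G_v$ generate $\mathcal G$. Each $\mathcal G_v$ is the completion of $\Gamma_v$, so $f_v$ extends continuously to $\mathcal G_v$. All these extensions have the same restriction $\hat f$ to $\hat\Gamma$.

Put $\mathcal N=\ker(\mathrm{pr})\cap\ker\hat f$. For each $v$ it equals $\ker(\mathrm{pr})\cap\ker f_v$. It is therefore normal in each $\mathcal G_v$, and hence in $\mathcal G$. Put
$$\mathcal J_v=\mathrm{pr}^{-1}(G(F_v)),\qquad \mathcal M_v=\mathcal J_v\cap\ker f_v .$$

The group $G(F_v)=SL_2(F_v)$ is generated by divisible subgroups, so it has no proper subgroup of finite index. Thus $\mathrm{pr}$ induces an isomorphism $\mathcal M_v/\mathcal N\cong G(F_v)$. It follows that $\mathcal M_v/\mathcal N$ is the smallest finite-index subgroup of $\mathcal J_v/\mathcal N$, and so it is characteristic. Since $\mathcal J_v$ is normal in $\mathcal G$, so is $\mathcal M_v$. Also $\mathcal G_v=\hat\Gamma\mathcal M_v$.

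Let $\mathcal M$ be the group generated by all the $\mathcal M_v$. It is normal in $\mathcal G$, and $\mathcal G=\hat\Gamma\mathcal M$. By normality, each element of $\mathcal M$ can be written as $m_1\cdots m_n$, with $m_i\in\mathcal M_{v_i}$ and the $v_i$ distinct.

Suppose such an element lies in $\hat\Gamma$. The $v_i$-component of its image is $\mathrm{pr}(m_i)$, which therefore lies in $SL_2(O_{v_i})\subset U$. Hence $m_i\in\hat\Gamma$, and $\hat f(m_i)=f_{v_i}(m_i)=1$.

So $\hat f$ factors through $\hat\Gamma/(\hat\Gamma\cap\mathcal M)=\mathcal G/\mathcal M$. The resulting homomorphism $\mathcal G\to Q$ agrees with $f_v$ on $\hat\Gamma\mathcal M_v=\mathcal G_v$. Restrict it to $\Gamma_P$. ∎

### 3.3. Proof of Theorem C

We use the following case of [PR, Theorem B]. The Margulis–Platonov conjecture, which is assumed there, is known for $SL_1(D)$; see [PlR, Ch. 9] and [Ra, §1].

**Theorem (Prasad–Rapinchuk).** *Let $P$ be a set of primes at which $D$ splits. Suppose that $P$ contains all but finitely many of the primes with a given Frobenius class in some finite Galois extension of $F$. Then every finite-index subgroup of $R[1/P]^1$ contains a principal congruence subgroup.*

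Let $\Delta\subset R[1/S]^1$ have finite index. Choose $K$ by Lemma 2.1, so that the primes of $S$ are good. Choose a finite group $Q$ and a homomorphism $f:\Gamma_S\to Q$ with kernel contained in $\Delta$.

Apply Proposition 3.1 to $f|_{\Gamma_{\mathfrak p}}$ for one $\mathfrak p\in S$. Let $P$ consist of $S$ together with the primes it provides. For $v\in S$, take $f_v=f|_{\Gamma_v}$. Lemma 3.2 gives $f_P:\Gamma_P\to Q$.

The subgroup generated by the $\Gamma_v$ with $v\in S$ is dense in $U_S$ and contains $\Gamma=G(F)\cap U$. It therefore equals $\Gamma_S$, and so $f_P$ extends $f$.

The kernel of $f_P$ has finite index in $R[1/P]^1$. By the Prasad–Rapinchuk theorem, it contains a principal congruence subgroup. The intersection of that subgroup with $\Gamma_S$ is a congruence subgroup of $R[1/S]^1$, and it lies in $\ker f\subset\Delta$. ∎

## 4. Proof of Theorem B

Let $x,y\in H^1(C_K(\mathbb C),A)_{\mathfrak m}$ satisfy $\pi_1^*x+\pi_2^*y=0$. Represent the components of $C_K$ by finitely many $h\in\hat D^\times$ with $h_{\mathfrak p}=1$.

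For each $h$, consider the amalgam (2.1) at $\mathfrak p$ for the level $hKh^{-1}$. The classes $x$ and $-y$ restrict to homomorphisms from its two vertex groups to $A$, and these agree on the edge group. They define a homomorphism from the amalgam to $A$. Its image is finite, because the amalgam is finitely generated. By Theorem C, it kills a congruence subgroup.

So there is $N\geq 3$, with $K(N)\subset K$, such that $x$ vanishes on $G(F)\cap hK(N)h^{-1}$ for each of our $h$. Take $K'\subset K(N)$ as in Lemma 2.1. The pullback of $x$ to $C_{K'}$ vanishes on the components given by the elements $h$. It is invariant under $K$, so it vanishes on every component.

Let $\Delta$ be the Galois group of $C_{K'}\to C_K$. By the Hochschild–Serre spectral sequence, $x$ lies in $H^1(\Delta,H^0(C_{K'}(\mathbb C),A))$, compatibly with almost all Hecke operators. Every residual system of eigenvalues in $H^0$ belongs to a sum of two characters. Since $\mathfrak m$ is non-Eisenstein, $x=0$. The same argument gives $y=0$. ∎

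## 5. Level raising on curves

Let $K$ be neat, let $\mathfrak p\nmid2\ell$ be a good prime of norm $q$, and let $\mathfrak m$ be non-Eisenstein. Write $C=C_K$, $C_0=C_{K_0(\mathfrak p)}$ and $\Sigma=\Sigma_K$. Give $\bar C$ the $\mathbb F_{q^2}$-structure whose Frobenius is $\varphi$.

The groups $H^0$ and $H^2$ of these curves vanish after localization at $\mathfrak m$. So there is an exact sequence
$$0\to H_C\to H^1(\bar C-\Sigma,\mathcal O(1))_{\mathfrak m}\to\mathcal O[\Sigma]_{\mathfrak m}\to0,\qquad H_C=H^1(\bar C,\mathcal O(1))_{\mathfrak m}.\tag{5.1}$$
Up to sign, its connecting map is the Abel–Jacobi map $\mathrm{AJ}_C:\mathcal O[\Sigma]_{\mathfrak m}\to H^1(\mathbb F_{q^2},H_C)$.

**Theorem 5.1.** *The map $\mathrm{AJ}_C$ is surjective. If $H_C\ne0$ and $\bar\rho_{\mathfrak m}(\mathrm{Frob}_{\mathfrak p})^2$ is not scalar, then its kernel is $\operatorname{Ann}_{\mathbb T}(H_C)\cdot\mathcal O[\Sigma]_{\mathfrak m}$.*

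*Proof.* **Step 1: the dual statement.** Put $A=\mathcal O[1/\ell]/\mathcal O$. Poincaré duality replaces $\mathfrak m$ by its image $\mathfrak n$ under the involution $T_v\mapsto S_v^{-1}T_v$, $S_v\mapsto S_v^{-1}$. The representation $\bar\rho_{\mathfrak n}$ is a twist of $\bar\rho_{\mathfrak m}$. Put
$$\mathsf M=H^0(\Sigma,A)_{\mathfrak n},\quad \mathsf H=H^1(\bar C,A)_{\mathfrak n},\quad \mathsf W=H^1(\bar C_0,A)_{\mathfrak n},\quad \mathsf V=H^1(C_{0,\bar F},A)_{\mathfrak n}.$$
Each is obtained by tensoring with $A$ the corresponding group with coefficients in $\mathcal O$, which is free. The dual of (5.1) is
$$0\to\mathsf M\xrightarrow{\partial}H^1_c(\bar C-\Sigma,A)_{\mathfrak n}\to\mathsf H\to0.$$

For $x\in\mathsf H$ fixed by $\varphi^*$, choose a lift $\tilde x$ and define $\delta x\in\mathsf M$ by $(1-\varphi^*)\tilde x=\partial\delta x$. Up to sign, $\delta$ is dual to $\mathrm{AJ}_C$. Put $J=\operatorname{Ann}_{\mathbb T}\mathsf H$. We must show that $\delta$ is injective and, under the extra hypothesis, that its image is $\mathsf M[J]$. The image is certainly contained in $\mathsf M[J]$.

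**Step 2: injectivity of $\delta$.** This step is Ribet's argument, as in [LT, §4.2]. By (F2) there is an exact sequence
$$0\to\mathsf M\xrightarrow{\iota}\mathsf W\xrightarrow{(i_1^*,i_2^*)}\mathsf H^{2}\to0.\tag{5.2}$$
The smooth locus of $\bar C_0$ consists of two copies of $\bar C-\Sigma$, and $\iota(m)$ is the image of the compactly supported class $(\partial m,0)$. On the smooth locus,
$$\pi_1^*\tilde x-\pi_2^*b^*\tilde x=(\tilde x,b^*\tilde x)-(\varphi^*\tilde x,b^*\tilde x)=(\partial\delta x,0).$$
Therefore
$$\pi_1^*x-\pi_2^*b^*x=\iota(\delta x).\tag{5.3}$$
If $\delta x=0$, then Theorem B and proper base change give $x=0$.

**Step 3: the old classes.** The vanishing cycle sequence is
$$0\to\mathsf W\to\mathsf V\to\mathsf M(-1)\to0.$$
Let $t$ be an element of inertia at $\mathfrak p$ whose image generates $\mathbb Z_\ell(1)$. The model of $C_0$ is regular. So by the Picard–Lefschetz formula, $t-1$ is, up to a unit, the composite
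$$\mathsf V\to\mathsf M(-1)\cong\mathsf M\xrightarrow{\iota}\mathsf V.$$
Since $\iota$ is injective, $\mathsf W$ is the module of inertia invariants in $\mathsf V$.

Let $\mathsf V^{\rm old}\subset\mathsf W$ be the image of $\pi_1^*+\pi_2^*$. It is a $\mathbb T[G_F]$-submodule of $\mathsf V[J]$. The composite $\mathsf H^2\to\mathsf W\to\mathsf H^2$ is
$$(x,y)\mapsto(x+a^*y,\ b^*x+y).\tag{5.4}$$
With rational coefficients this map is invertible, because the eigenvalues of $\varphi^*=a^*b^*$ have absolute value $q$. It is therefore surjective on the divisible group $\mathsf H^2$.

By (5.2), $\mathsf W/\mathsf V^{\rm old}$ is then a quotient of $\mathsf M$. So $\mathrm{Frob}_{\mathfrak p}^2$ acts on it as a power of $\langle\mathfrak p\rangle$. This operator comes from an element $z\in\mathbb T$, since $\langle\mathfrak p\rangle=\langle v\rangle$ for primes $v$ in a suitable ray class.

**Step 4: $\mathsf V[J]=\mathsf V^{\rm old}$.** Assume the extra hypothesis. Let $\mathbb T_0$ be the image of $\mathbb T$ in $\operatorname{End}(\mathsf V)$. It is a reduced local ring, finite and flat over $\mathcal O$.

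By [Ca2], $H^1(C_{0,\bar F},\bar{\mathbb Q}_\ell)_{\mathfrak n}$ is a direct sum of the two-dimensional representations attached to its systems of Hecke eigenvalues. Their common residual representation is a twist of $\bar\rho_{\mathfrak m}$, and so is absolutely irreducible. By [Ca3], they are the specializations of a single representation $\rho:G_F\to GL_2(\mathbb T_0)$.

The map $\rho:\mathbb T_0[G_F]\to M_2(\mathbb T_0)$ is surjective, by Burnside's theorem and Nakayama's lemma. Its kernel kills the rational cohomology, hence the integral cohomology, hence $\mathsf V$. Thus $\mathsf V$ is an $M_2(\mathbb T_0)$-module, on which $G_F$ acts through $\rho$.

The ring $\mathbb T/J$ is a reduced $\mathcal O$-flat quotient of $\mathbb T_0$. Its characteristic zero points occur in the cohomology of $C$, which has good reduction at $\mathfrak p$. So $\rho$ modulo $J$ is unramified at $\mathfrak p$. Inertia therefore acts trivially on $\mathsf V[J]$, and Step 3 gives $\mathsf V[J]\subset\mathsf W$.

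Again by Step 3, the $M_2(\mathbb T_0)$-module $\mathsf V[J]/\mathsf V^{\rm old}$ is killed by $\rho(\mathrm{Frob}_{\mathfrak p}^2)-z$. By hypothesis, this matrix is non-zero modulo the maximal ideal of $\mathbb T_0$. So it generates $M_2(\mathbb T_0)$ as a two-sided ideal, and the module is zero.

**Step 5: the image of $\delta$.** Let $m\in\mathsf M[J]$. By Step 4, $\iota(m)=\pi_1^*x+\pi_2^*y$ for some $x,y\in\mathsf H$. By (5.2), the map (5.4) kills $(x,y)$. So $y=-b^*x$ and $x=\varphi^*x$. Now (5.3) gives $m=\delta x$. ∎

## 6. Proof of Theorem A

We return to the notation of §1.1. For $g=1$, parts (1) and (3) follow from Theorem 5.1. Assume that $g\geq3$. We use three known results.

**(G1) Geometry** [LT, §§3.7, 3.8, 4.2]. For each $\mathfrak a\in\mathfrak B$ there is a smooth proper subvariety $Z_{\mathfrak a}\subset\bar X$ of codimension $r$, with an $r$-fold iterated $\mathbb P^1$-bundle map $Z_{\mathfrak a}\to\bar C_{\mathfrak a}$. Here $C_{\mathfrak a}$ is a Shimura curve of level $K$, for a quaternion algebra with the same finite ramification as $B$. These maps are defined over $\mathbb F_{q^2}$ and are Hecke equivariant. They identify $\Sigma$ with the supersingular set of $\bar C_{\mathfrak a}$. The component indexed by $(\mathfrak a,s)$ is the fibre over $s$.

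Put $H'=\bigoplus_{\mathfrak a}H_{C_{\mathfrak a}}$. Pulling back to the $Z_{\mathfrak a}$ and pushing forward gives maps
$$\mathrm{Gys}:H'\to H,\qquad \mathrm{Res}:H\to H'.$$
They commute with $\mathbb T$ and $\sigma$.

**(G2) Eigenvalues** ([BL], [Ca2]; see [LT, §4.2]). After extending scalars to $\bar{\mathbb Q}_\ell$, the modules $H$ and $H_{C_{\mathfrak a}}$ are semisimple over $\mathbb T$, and the same cuspidal representations $\Pi$ contribute to each. Let $\alpha_\Pi,\beta_\Pi$ be the Frobenius eigenvalues of $\Pi$ at $\mathfrak p$, and put $m_\Pi=\dim(\Pi_B^\infty)^K$.

Up to a power of the central character at $\mathfrak p$, the eigenvalues of $\sigma$ on the $\Pi$-part of $H$ are
$$q^{g+1}\alpha_\Pi^{-2i}\beta_\Pi^{-2(g-i)}\qquad(0\le i\le g),$$
with multiplicities $m_\Pi\binom gi$. On $H_{C_{\mathfrak a}}$ they are those with $i=r$ and $i=r+1$, each with multiplicity $m_\Pi$.

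**(G3) The determinant** ([TX]; see the proof of [LT, Proposition 4.10]). On the $\Pi$-part of $H'$, the determinant of $\mathrm{Res}\circ\mathrm{Gys}$ is a power of $(\alpha_\Pi-\beta_\Pi)^2/\alpha_\Pi\beta_\Pi$, up to a sign and a power of $p$.

**The two twists agree.** We first check that the twist of §1.1 induces on $\bar C_{\mathfrak a}$ the $\mathbb F_{q^2}$-structure of §5. The Shimura datum used for $C_{\mathfrak a}$ in [LT] differs from that of §2 by a central cocharacter. So the two Frobenius maps differ by translation by a central idèle $z$, which is independent of the prime-to-$p$ level. Both maps fix all supersingular points.

At a level contained in $K(N)$ with $N\geq3$, (F3) therefore gives a relation $zh=\gamma hu$, with $\gamma\in D'^\times$ and $u$ in the level. Then $\gamma^2/\nu(\gamma)$ is a root of unity congruent to 1 modulo $N$, so it equals 1. Hence $\gamma\in F^\times$, and $z$ acts trivially on the curve. It then acts trivially at level $K$ as well.

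Cycle classes commute with flat pullback and proper pushforward. So $\mathrm{AJ}$ is the composite
$$M\xrightarrow{\ \oplus\,\mathrm{AJ}_{C_{\mathfrak a}}\ }H'/(\sigma-1)H'\xrightarrow{\ \mathrm{Gys}\ }H/(\sigma-1)H.\tag{6.1}$$

**Residual eigenvalues.** For each contributing $\Pi$, we may order the eigenvalues so that $(\alpha_\Pi,\beta_\Pi)$ reduces to $(\epsilon,\epsilon q)$. The central character at $\mathfrak p$ then reduces to 1. Put $m=\sum m_\Pi>0$. By (G2), the characteristic polynomial of $\sigma$ on $H\otimes k$ is
$$\prod_{i=0}^g\bigl(t-q^{2(i-r)}\bigr)^{m\binom gi}.\tag{6.2}$$
We have $|\mathfrak B|=\binom gr=\binom g{r+1}$. So the characteristic polynomial on $H'\otimes k$ is exactly the product of the factors with $i=r$ and $i=r+1$.

The roots of the remaining factors are
$$q^{2j},\qquad j\in\{-r,\dots,-1\}\cup\{2,\dots,r+1\}.$$
Since $r\ge1$, condition $(*)$ holds if and only if none of these roots equals 1 in $k$.

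**Proof of (1).** Assume $(*)$. Then $q\ne1$ in $k$, so by (G3) the determinant of $\mathrm{Res}\circ\mathrm{Gys}$ is a unit. Hence
$$H=\mathrm{Gys}(H')\oplus\ker(\mathrm{Res}),$$
and $\mathrm{Gys}$ is injective. By (6.2), $\sigma-1$ is invertible on $\ker(\mathrm{Res})$. So the second map in (6.1) is an isomorphism.

The modules $H$ and $H_{C_{\mathfrak a}}$ are $\mathcal O$-free, so by (G2) they have the same annihilator $I$. Since $q^2\neq1$ in $k$, the matrix $\bar\rho_{\mathfrak m}(\mathrm{Frob}_{\mathfrak p})^2$ is not scalar. By Theorem 5.1, the first map in (6.1) is surjective with kernel $IM$. This gives the isomorphism. The statement for $J\supset I$ follows by tensoring with $\mathbb T/J$.

**Proof of (2).** Let $H_1\subset H$ and $H'_1\subset H'$ be the direct summands on which $\sigma-1$ is topologically nilpotent. If $(*)$ fails, then (6.2) gives $\operatorname{rank}H_1>\operatorname{rank}H'_1$. So $N=H_1/\mathrm{Gys}(H'_1)$ is non-zero.

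By Nakayama's lemma, $N/(\mathfrak m,\sigma-1)N\ne0$. By (6.1), this module is a quotient of the cokernel of $\mathrm{AJ}$ modulo $\mathfrak m$. ∎

## 7. The hypothesis (V)

Caraiani and Tamiozzo [CT, §1.1] prove the following for Hilbert modular varieties, and its analogue for compact quaternionic Shimura varieties. Let $\ell>2$ and let $\mathfrak m$ be non-Eisenstein. Then (V) holds in either of these situations:

- $\bar\rho_{\mathfrak m}$ has non-solvable image;
- there is a good odd prime $p'\ne\ell$, totally split in $F$, such that at no place above $p'$ do the Frobenius eigenvalues of $\bar\rho_{\mathfrak m}$ have ratio $p'^{\pm1}$.

Let $\tilde F$ be the Galois closure of $F$, and put $n=[\tilde F(\mu_\ell):\tilde F]$. If $\ell$ is unramified in $F$, then $n=\ell-1$.

**Proposition 7.1.** *A non-Eisenstein ideal $\mathfrak m$ satisfies (V) in each of the following cases:*

1. *$g=1$;*
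2. *$(*)$ holds and the projective image of $\bar\rho_{\mathfrak m}$ is not dihedral;*
3. *$n>5g$.*

*Proof.* Case (1) holds because $H^0$ and $H^2$ of a Shimura curve are Eisenstein. So let $g\geq3$, and let $\chi$ be the mod $\ell$ cyclotomic character. The group $\chi(G_{\tilde F})$ is cyclic of order $n$.

This group contains $-1$, since $\tilde F$ is totally real. It contains $q$, since the Frobenius of the inert prime $p$ has order $g$ in $\mathrm{Gal}(\tilde F/\mathbb Q)$. In case (2) we have $q^4\ne1$, so $n\geq6$. The same bound holds in case (3). Hence $\ell\geq7$, and by [CT] we may assume that the image is solvable. By Dickson's theorem, the projective image is then $A_4$, $S_4$ or dihedral.

Let $\mathcal B\subset G_{\tilde F}$ be the set of $\gamma$ for which the eigenvalues of $\bar\rho_{\mathfrak m}(\gamma)$ have ratio $\chi(\gamma)^{\pm1}$. It is stable under conjugation by $G_F$, so it has at most $g$ conjugates under $G_{\mathbb Q}$. By Chebotarev's theorem and [CT], it suffices to find an element of $G_{\tilde F}$ outside all these conjugates.

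For $A_4$ and $S_4$, take any $\gamma$ such that $\chi(\gamma)$ has order $n>4$. This proves (2).

In the dihedral case, write $\bar\rho_{\mathfrak m}=\mathrm{Ind}_{G_E}^{G_F}\psi$ over $\bar k$. Let $\eta$ be the ratio of $\psi$ and its conjugate. Put $G_1=G_{\tilde F}\cap G_E$, which has index $d\le2$ in $G_{\tilde F}$.

The characters $\eta\chi$ and $\eta^{-1}\chi$ of $G_1$ are conjugate under $G_F$, so they have the same order $e$. Their product is $\chi^2$, so $e\ge n/(2d)$. The set $\mathcal B\cap G_1$ is the union of their kernels. Its measure in $G_{\tilde F}$ is therefore at most $2/(de)\le4/n$.

Outside $G_1$ the eigenvalue ratio is $-1$, so the rest of $\mathcal B$ has measure at most $1/n$. If $n>5g$, the conjugates of $\mathcal B$ have total measure less than 1. This proves (3). ∎
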